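# Every mapping class of a rational surface contains an entropy minimizer

Claude

*Autonomous unpublished manuscript*

**Abstract.** Yomdin's theorem bounds the topological entropy of a smooth diffeomorphism from below by the logarithm of its spectral radius on homology. We prove that this bound is attained in every homotopy class of orientation-preserving diffeomorphisms of every rational surface. For classes of spectral radius greater than one on $\mathbb{CP}^2\#n\overline{\mathbb{CP}}{}^2$, Wang and Wilkinson proved this when $n=2$ and left it open for all $n\ge3$.

## 1. Introduction

All diffeomorphisms are $C^\infty$ and preserve orientation. If $f$ is a diffeomorphism of a closed simply connected 4-manifold, Yomdin's theorem [Yo] gives
$$h_{\rm top}(f)\ \ge\ \log\rho(f_*),\tag{1}$$
where $\rho(f_*)$ is the spectral radius on $H_2$. A question going back to Shub and Sullivan [SS] asks whether some diffeomorphism isotopic, or at least homotopic, to $f$ attains this bound; see [FL, WW1].

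We consider the manifolds underlying rational surfaces, namely $S^2\times S^2$ and $M_n=\mathbb{CP}^2\#n\overline{\mathbb{CP}}{}^2$. The best previous results are these.

- Automorphisms of compact Kähler manifolds attain (1), by Gromov [Gr]. McMullen [McM] realized by automorphisms the elements of the Weyl group $W_n$ that have no periodic roots. Uehara [Ue] realized every spectral radius occurring in $W_n$. Automorphisms fix the canonical class, and have zero entropy when $n\le9$.
- Wang and Wilkinson [WW1] attained (1) in every homotopy class on $M_2$ with $\rho>1$. On each $M_n$, $n\geq 2$, they attained it in a class with the smallest $\rho>1$. Their maps are Smale diffeomorphisms, that is, structurally stable with zero-dimensional nonwandering set. They state that for $n\ge3$ they do not know whether every class with $\rho>1$ contains a minimizer [WW1, §1.1].
- On other manifolds, Farb and Looijenga [FL] attained (1) in certain classes on the K3 surface. Wang and Wilkinson [WW2] have general results in dimension at least six, mostly after passing to powers.

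**Theorem.** *Let $M$ be $S^2\times S^2$ or $M_n$, with $n\ge0$ arbitrary. Every diffeomorphism $f$ of $M$ is topologically isotopic, and hence homotopic, to a diffeomorphism $g$ with*
$$h_{\rm top}(g)=\log\rho(f_*).$$

No power of $f$ is taken. For $n\le9$ the theorem covers all of $\pi_0\mathrm{Homeo}^+(M_n)$, by Wall [Wa]. It gives zero-entropy representatives of all classes with $\rho=1$, including the finite-order classes that contain no finite-order diffeomorphism [LLR].

We do not claim that $g$ is smoothly isotopic to $f$, or that it is structurally stable. Those refinements are asked for in [WW1, §1.5].

**Method.** We use the idea by which Lee [Le] solved the Nielsen realization problem for involutions of del Pezzo surfaces. The Coxeter structure of the mapping class group isolates the irreducible classes, birational geometry realizes them, and equivariant gluing supplies the rest. The new difficulty is that an irreducible class of infinite order need not fix any canonical class. For most such classes we turn a birational map into a diffeomorphism that is still holomorphic wherever there is recurrence. The Lefschetz formula then bounds its entropy (§6). The remaining family is treated by degeneration and positivity of intersections (§7).

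Call an isometry $w$ of $H_2(M)$ **good** if it is induced by a diffeomorphism $g$ that has a fixed point and satisfies $h_{\rm top}(g)\le\log\rho(w)$. Diffeomorphisms with the same action on $H_2$ are topologically isotopic [Qu]. By (1), it suffices to prove that every isometry induced by a diffeomorphism is good. Goodness is invariant under conjugation by such isometries.

## 2. Reduction by Coxeter theory

Let $n\ge2$, let $L=H_2(M_n;\mathbb Z)$ have its standard basis $H,E_1,\dots,E_n$, and put $K=-3H+\sum E_i$. Write $s_x$ for the reflection in $x$. The simple roots are
$$\alpha_0=H-E_1-E_2-E_3\quad(\text{omitted if }n=2),\qquad \alpha_i=E_i-E_{i+1}\quad(1\le i<n).$$
Their reflections generate $W_n$, with root system $\Phi=\Phi_n$. A set $J$ of simple roots generates $W_J$ and $\Phi_J$.

An *exceptional class* is the class of a $(-1)$-curve on a very general blowup of the plane. For $n\ge3$ these classes form the orbit $W_nE_n$. For $n=2$ they are $E_1$, $E_2$ and $H-E_1-E_2$. Distinct exceptional classes have nonnegative product. Let $G_n$ be generated by $W_n$ and the reflections in exceptional classes. We use three known facts.

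**(F1)** [Wa; LL, Theorem 3.1] The isometries induced by diffeomorphisms are exactly the $\pm w$ with $w\in G_n$. The group $G_n$ is a Coxeter group. Its simple roots are those of $W_n$, together with $E_n$ and, if $n=2$, $H-E_1-E_2$.

**(F2)** (Nagata; see [DO].) On a very general blowup, the bases of $L$ that come from blowdowns to the plane form one $W_n$-orbit. Pairwise orthogonal exceptional classes are represented by disjoint curves. Contracting these gives $\mathbb P^1\times\mathbb P^1$ or again a very general blowup of the plane.

**(F3)** [Bo] In $W_n$ or $G_n$, the stabilizer of a vector that pairs nonnegatively with all simple roots is generated by the simple reflections fixing it. The roots in a negative definite subspace form a $W_n$-translate of a finite $\Phi_J$. If $u\in W_n$ preserves a finite $\Phi_J$, then $u=vu'$ with $v\in W_J$ and $u'J=J$.

Every $w\in G_n$ can be written
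$$w=u\,s_{e_r}\cdots s_{e_1},\qquad u\in W_n,\quad e_i\text{ exceptional}.\tag{2}$$
If $r\ge1$, extend the sequence to all $i\in\mathbb Z$ by $e_{i+r}=u^{-1}e_i$. Shifting the indices replaces $w$ by a conjugate. Let $V$ be the real span of the $e_i$. By Cayley–Hamilton, the $e_i$ with $i$ in any half-line already span $V$.

A *cancellation* is a pair $j<k$ with $e_j=e_k$ and $e_i\cdot e_j=0$ for $j<i<k$. Put
$$\pi_kx=x+(x\cdot e_k)e_k,\qquad x_{j,k}=\pi_k\cdots\pi_{j+1}e_j,\qquad b_{kj}=x_{j,k-1}\cdot e_k .$$
Then
$$\pi_kx\cdot\pi_ky=x\cdot y+(x\cdot e_k)(y\cdot e_k).\tag{3}$$

**Proposition 2.1.** *Every $w\in G_n$ is conjugate in $G_n$ to an element of one of these types.*

- **(A)** *$w=w'\oplus c$ for a splitting $M_n=M'\#k\overline{\mathbb{CP}}{}^2$, where $k\ge1$, $M'$ is rational, and $w'$ is induced by a diffeomorphism.*
- **(B)** *$w$ fixes $H-E_1$.*
- **(C)** *$w\in W_n$, and either $\rho(w)>1$ or $n\le9$.*
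- **(D)** *$w$ has the form (2) with $r\ge1$ and no cancellation, and for each $j$ we have $x_{j,k}^2>0$ for large $k$. In particular $V^\perp$ is negative definite.*

*Proof.* Suppose $u$ permutes a nonempty orthogonal family $\mathcal F$ of exceptional classes, and each $e_i$ lies in $\mathcal F$ or is orthogonal to it. Then (A) holds. Indeed, contract $\mathcal F$ to get $M'$. By (F2), either $M'=S^2\times S^2$ or $u$ restricts to an element of the Weyl group of $M'$.

Now choose a conjugate of $w$ and an expression (2) with $r$ minimal.

Suppose $r=0$ and (C) fails. Then $w$ is elliptic or parabolic, so it fixes a nonzero integral $x$ in the closed positive cone. Minimizing $x\cdot H$ over the $W_n$-orbit and sorting coordinates, we may assume that $x\cdot\alpha_i\ge0$ for all $i$. Since $K^2<0$, the vector $x$ is not a multiple of $K$, so some $x\cdot\alpha_i>0$. By (F3), $w$ is a product of the other simple reflections. If $i=1$, then (B) holds. Otherwise $w$ permutes $\{H-E_1-E_2,E_3,\dots,E_n\}$ when $i=2$, and $\{E_{i+1},\dots,E_n\}$ when $i\neq 2$. So (A) holds.

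Suppose $r\ge1$ and $(j,k)$ is a cancellation. If $k\equiv j \pmod r$, then by periodicity $e_j$ is orthogonal to every $e_i$ with $i\not\equiv j\pmod{k-j}$. Hence (A) holds with $\mathcal F=\{e_j,e_{j+r},\dots,e_{k-r}\}$.

If $k\not\equiv j$ and $k>j+1$, interchange the commuting factors in positions $j,j+1$, and in all their translates by multiples of $r$. This gives a shorter cancellation whose ends are still incongruent. Eventually two adjacent factors cancel, contradicting minimality.

Finally, suppose there is no cancellation. Fix $j$. There is a first $i>j$ with $e_i\cdot e_j\ne0$, and $b_{ij}=e_i\cdot e_j>0$. By (3),
$$x_{j,k}^2=-1+\sum_{j<l\le k}b_{lj}^2 .$$
If this is never positive, then $b_{ij}=1$, and the isotropic vector $F=e_i+e_j$ is orthogonal to all later $e_l$. So $F$ spans the radical of $V$. Since $K\cdot F=-2$, we get $uF=F$ and $wF=F$. On a very general blowup, $F$ is the fibre class of a conic bundle, which can be contracted to $\mathbb F_1$. By (F2), (B) holds after conjugation. If this happens for no $j$, then (D) holds. ∎

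## 3. Gluing without adding entropy

**Lemma 3.1.** *Let a diffeomorphism $g$ of a compact manifold preserve a smooth function $\mu$. Then $g$ is isotopic to a diffeomorphism $g'$ whose invariant measures are carried by the boundary and the critical set of $\mu$. Moreover $g'=g$ on the critical set, and $g'=g$ to infinite order along the boundary.*

*Proof.* Compose $g$ with the time-one map of $-\beta\nabla\mu$, where $\beta$ is positive in the interior and flat at the boundary. Off the stated sets, $\mu$ strictly decreases. ∎

**Lemma 3.2.** *Let finitely many points lie on a compact connected regular level of a function $\mu$ on a 4-manifold. Blow them up using complex coordinates $(x,y)$ in which $\mu$ is a fixed function of $\operatorname{Re}x$. Then every signed permutation of the exceptional classes is induced by a diffeomorphism that preserves $\mu$ and is supported near that level. The function $\mu$ has one critical point on each exceptional sphere.*

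*Proof.* The germs $(x,y)\mapsto(x,y)$ and $(x,y)\mapsto(\bar x,\bar y)$ preserve the levels and their orientations. So a level-preserving isotopy can permute the points with any choice of these germs. Its final map lifts to the blowup, and the second germ reverses the exceptional class. The critical point is the origin of the chart $x=sy$. ∎

An *ADE block* $N$ is a finite disjoint union of plumbings of $(-2)$-spheres along ADE Dynkin diagrams. Put $Q=H_2(N)$. Its Weyl group $W(N)$ acts trivially on $H_1(\partial N)=Q^*/Q$. Call a Morse function on $N$ *admissible* if $\partial N$ is its regular top level and all its critical points have index at most two.

**Lemma 3.3.** *Let $a$ be an isometry of $Q$ and $b$ a diffeomorphism of $\partial N$. Suppose they induce the same permutation of components and the same map of $Q^*/Q$. Then some diffeomorphism $g$ of $N$ induces $a$, equals $b\times\mathrm{id}$ on a collar, and preserves an admissible function.*

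*Proof.* Each boundary component is $S^3/\Gamma$ with $\Gamma\subset SU(2)$. Its diffeomorphisms are isotopic to isometries [McC]. The component group of the orientation-preserving isometry group is $\pi_0(N_{SU(2)}(\Gamma)/\Gamma)$. This is the symmetry group of the Dynkin diagram, and it acts faithfully on $Q^*/Q$. So the boundary map of any $g$ inducing $a$ is isotopic to $b$, and we can run that isotopy level by level in a collar. We may therefore ignore $b$.

It suffices to treat connected $N$. That case lets us identify the components in a cycle of $a$, and then realize the return map. We induct on the rank of $Q$. Write $W=W(N)$.

We recall the deformation theory of the corresponding surface singularity [Br, Lo, Sl].

- Its semiuniversal deformation is a family of affine surfaces $S_{[\eta]}\subset\mathbb C^3$, with $[\eta]\in Q_{\mathbb C}/W$.
- The minimal resolution of $S_{[\eta]}$, cut off by a large ball, is identified with $N$ so that the residue 2-form has periods $x\mapsto\eta\cdot x$. The exceptional curves form a base of the roots orthogonal to $\eta$.
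- The family is equivariant for a linear action of $\mathbb C^*\times\Sigma$, where $\Sigma$ is a finite unitary group inducing all diagram symmetries. An element $\gamma=(\lambda,\sigma)$ multiplies the residue forms by a character $\chi(\gamma)$ that is nontrivial on $\mathbb C^*$. It induces on $Q$ an element of $W\sigma$, as its action on the boundary shows.

Choose $\eta\ne0$ with $a\eta=\zeta\eta$. Then $\zeta$ is a root of unity. Choose $\gamma$ with $a\in W\sigma$ and $\chi(\gamma)=\zeta^{-1}$. It has finite order. It sends $[\eta]$ to $[\zeta^{-1}a\eta]=[\eta]$, so it acts on $N$.

Its action $\gamma_*\in Wa$ satisfies $\gamma_*\eta=\zeta\eta$. Hence $a\gamma_*^{-1}$ lies in the stabilizer of $\eta$ in $W$. This stabilizer is the Weyl group of the exceptional curves, which span a lattice of smaller rank.

On $S_{[\eta]}$ take the $\gamma$-invariant function $|z|^2+\epsilon\sum\beta_i(z)\log|z-z_i|^2$, where the $\beta_i$ are cutoffs near the singular points $z_i$. For small $\epsilon$ it is strictly plurisubharmonic. In the resolution, a high sublevel set is $N$, and a low one is an ADE block $N'$ around the exceptional curves. Perturb the function equivariantly to be Morse on $N\setminus N'$. Its indices there are at most two, by plurisubharmonicity.

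By induction, replace $\gamma$ on $N'$ by a diffeomorphism that has the same boundary values, induces $a|_{H_2(N')}$, and preserves an admissible function. The resulting map of $N$ induces $a$. ∎

**Proposition 3.4.**

(a) *If $w'$ is good on $M'$ and $c$ is a signed permutation, then $w'\oplus c$ is good on $M'\#k\overline{\mathbb{CP}}{}^2$.*

(b) *Let $f$ be a diffeomorphism of a compact complex surface. Suppose $f$ preserves an ADE configuration $D$ of $(-2)$-curves, is holomorphic or antiholomorphic near $D$, and fixes a point off $D$. Then for each $v$ in the Weyl group of $D$, the isometry $vf_*$ is induced by a diffeomorphism with a fixed point and entropy at most $h_{\rm top}(f)$.*

*Proof.* We use a real blowup as in [FL], smoothed by a flat change of coordinate as in [Pa].

In (a), let $f$ witness the goodness of $w'$, and mark a fixed point. In (b), contract $D$ and mark the resulting points. Near the marked points the space is $\mathbb R^4/\Gamma$, and $f$ lifts to local diffeomorphisms of $\mathbb R^4$. In (b) this uses Hartogs' theorem.

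Replace each marked point by its space of directions $S^3/\Gamma$, obtaining a compact manifold $\hat X$. In polar coordinates $f$ is $(r,\theta)\mapsto(rA(r,\theta),B(r,\theta))$, with $A>0$ and $B$ smooth up to $r=0$. Use the collar coordinate $s$ defined by $r=\exp(-\exp(1/s))$. Then $f$ sends $s$ to
$$\frac{s}{1+s\log(1-e^{-1/s}\log A)} .$$
So along $s=0$, the map $f$ agrees to infinite order with $\mathrm{id}\times b$, where $b$ is the action of the derivative on directions. Like every map of directions induced by a linear map, $b$ has zero entropy.

We fill in $\partial\hat X$ by a manifold $N$ with a diffeomorphism extending $b$.

- In (b), take the block of $D$ and apply Lemma 3.3 to $vf_*$ and $b$.
- In (a), apply Lemma 3.2 to a ball with $\mu=|z|^2$ and $k$ points. Interpolate to $b$ level by level near the boundary, using a path in $GL_4^+(\mathbb R)$. The centre is fixed.

In both cases Lemma 3.1 makes the map on $N$ have zero entropy, and it glues smoothly to $f$. The variational principle gives the entropy bound. The glued manifold is the required one. The action on $H_2(\hat X;\mathbb Q)\oplus H_2(N;\mathbb Q)$ is as claimed. ∎

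## 4. Type (B)

**Proposition 4.1.** *If $w\in G_n$ fixes $F=H-E_1$, then $\pm w$ are good.*

*Proof.* Realize $M_n$ by blowing up $\mathbb F_1$ at the points of a real section over the $(n-1)$-th roots of unity. Let $z:M_n\to\mathbb P^1$ be the ruling, and put $\mu=(|z|^2-1)/(|z|^2+1)$. Its critical set consists of the fibres over $0$ and $\infty$ and finitely many points.

Consider the group of diffeomorphisms that preserve $\mu$ and act on those two fibres by the identity or by complex conjugation. By Lemma 3.1, each of its elements induces a good isometry.

By (F3), the stabilizer of $F$ is generated by the reflections in $E_n$, in $E_i-E_{i+1}$ for $i\ge2$, and in $(F-E_2)-E_3$. For $n=2$ the last class is replaced by $F-E_2$. Each generator is a signed permutation of a set of classes consisting of one component from each singular fibre. By Lemma 3.2, each is induced by an element of our group. Complex conjugation also belongs to the group, and it induces $-1$ times a permutation of $E_2,\dots,E_n$. ∎

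## 5. Cuspidal cubics and type (C)

We recall a standard construction [Ha, McM]. Given $\xi\in L_{\mathbb R}$, parametrize the cubic $y=x^3$ by $t=x+\xi\cdot H/3$. Its cusp is at $t=\infty$. Blow up successively the points $t=\xi\cdot E_i$ of its strict transform. Call the resulting surface $X_\xi$, and the final strict transform $C$.

The curve $C$ is anticanonical. If a curve of class $x$ misses the cusp, the $t$-coordinates of its intersections with $C$ sum to $\xi\cdot x$. Each simple root orthogonal to $\xi$ is the class of a $(-2)$-curve disjoint from $C$. For $J\perp\xi$, let $D_J$ be the union of the curves with classes in $J$.

Complex conjugation acts on $X_\xi$ and induces $-1$. There are also two kinds of isomorphisms.

**(I1)** For $\lambda\ne0$, the map $(x,y)\mapsto(\lambda x,\lambda^3y)$ gives $X_\xi\cong X_{\lambda\xi+\kappa K}$. It induces the identity on $L$ and $t\mapsto\lambda t-\kappa$ on $C$.

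**(I2)** Let $u\in W_n$. Suppose $\xi\cdot\beta\ne0$ for every positive root $\beta$ with $u\beta<0$. Then there is an isomorphism $X_\xi\cong X_{u\xi}$ that induces $u$ and preserves $t$.

For a simple reflection, (I2) either reorders two distinct points or performs the quadratic transformation at three non-collinear, possibly infinitely near, points. The general case follows along a reduced word.

**Proposition 5.1.** *If $w$ has type (C), then $\pm w$ are good.*

*Proof.* After conjugation, we will find $\xi$ and a finite $w$-invariant $\Phi_J\perp\xi$ with two properties. First, $w\xi\in\mathbb R^*\xi+\mathbb RK$. Second, if $w=vw'$ as in (F3), then (I2) applies to $w'$ and $\xi$.

Given these, (I1) and (I2) yield an automorphism of $X_\xi$ inducing $w'$. Composing it with conjugation gives a map inducing $-w'$. Both maps fix the cusp and preserve $D_J$. By [Gr], applied to their squares, both have entropy $\log\rho(w')=\log\rho(w)$. Proposition 3.4(b) then finishes the proof.

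If $n\le8$, take $\xi=0$ and let $J$ be the set of all simple roots. Then $w'=1$.

If $\rho(w)>1$, let $\xi$ be the leading eigenvector. It is isotropic and spans an irrational line, so $L\cap\xi^\perp$ is negative definite. Conjugate so that $\Phi\cap\xi^\perp=\Phi_J$. Since $w'J=J$, (I2) applies.

If $n=9$, then $W_9$ acts as an affine Weyl group on the Euclidean space $\{x:x\cdot K=-1\}/\mathbb RK$. The isometry $w$ fixes a point or translates a line. Let $x$ represent that point, or a general point of that line. Conjugate so that $x$ is in the closed fundamental alcove. The roots vanishing at $x$ then form a finite $w$-invariant $\Phi_J$. Put $\xi=x-w^{-1}x$. Then $\xi\perp J$ and $w\xi\equiv\xi$ modulo $K$. If $\beta>0>w'\beta$, then $\beta\notin\Phi_J$, and so
$$\beta\cdot x>0>w'\beta\cdot x=\beta\cdot w^{-1}x.$$
Hence $\beta\cdot\xi\ne0$. ∎

## 6. Type (D) with $r\ge2$

### 6.1. Parameters

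Let $\delta,q_1,\dots,q_r$ be indeterminates, and put $q_{i+r}=\delta q_i$. Define
$$\xi_j=\sum_{i\le j}q_ie_i,\qquad p_j=\xi_{j-1}\cdot e_j,\qquad p_j'=\xi_j\cdot e_j=p_j-q_j .$$
The series are geometric in $u/\delta$. So these are linear forms in $q_1,\dots,q_r$ over $\mathbb Q(\delta)$. They satisfy
$$u\xi_r=\delta\xi_0,\qquad p_{j+r}=\delta p_j,\qquad p'_{j+r}=\delta p'_j .$$

**Lemma 6.1.** *There are real values of the parameters, with $\delta>1$, such that:*

1. *for each $j$, $L\cap\xi_j^\perp=L\cap V^\perp$;*
2. *the numbers $p_j,p'_j$ $(j\in\mathbb Z)$ are nonzero and pairwise distinct;*
3. *the number $\nu=\delta^{n-3}\prod_{j=1}^rp_j/p'_j$ satisfies $|\nu|<1$.*

*Proof.* We will choose algebraically independent values. It then suffices to check statements 1 and 2 formally, by comparing coefficients of the $q_i$, $i\in\mathbb Z$.

Statement 1 holds because half-lines span $V$. For the same reason $p_k\neq0$. The last term of $p'_k$ is $-q_k$. So $p'_k$ is nonzero, and differs from $p'_j$ for $j<k$ and from $p_j$ for $j\le k$. If $p_k=p'_j$ with $j<k$, then $(j,k)$ is a cancellation. If $p_k=p_j$ with $j<k$, then $e_j-e_k\perp V$ and $e_j\cdot e_k=0$, which contradicts $e_j^2=-1$. This proves statement 2.

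We claim that $\prod p_j/p'_j$ depends on $q$. Iterating $\xi_k=\pi_k\xi_{k-1}-p'_ke_k$ gives, as series in $1/\delta$,
$$p_k=-\sum_{j<k}b_{kj}\,p'_j .$$
The forms $p'_1,\dots,p'_r$ are linearly independent, because their matrix is triangular with diagonal $-1$ modulo $1/\delta$.

If the claim failed, unique factorization would make each $p_k$ proportional to one of these forms. Then for each $k$, the $j$ with $b_{kj}\ne0$ would lie in one residue class modulo $r$. Since $r\ge2$, we would have $b_{k0}b_{k1}=0$ for all $k\ge2$. Now $x_{0,1}\cdot x_{1,1}=0$, so (3) would give $x_{0,k}\cdot x_{1,k}=0$ for all $k$. For large $k$ both vectors have positive square. This is impossible in signature $(1,n)$.

Fix a transcendental $\delta>\rho(u)$. By the claim, some linear factor of the numerator of $\nu$ does not cancel. Near a general real point of its zero hyperplane we have $|\nu|<1$. Choose $q$ there, algebraically independent over $\mathbb Q(\delta)$. ∎

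### 6.2. A birational map with a sink and a source

Conjugate by $W_n$ so that $\Phi\cap V^\perp=\Phi_J$, and write $u=vu'$ as in (F3). Since $v$ fixes $V$ pointwise, $u'\xi_r=\delta\xi_0$. Put $X_j=X_{\xi_j}$. By (I1) and (I2), there is an isomorphism $\iota:X_r\to X_0$ inducing $u'$ and $t\mapsto t/\delta$. To treat $-w$, we compose $\iota$ with complex conjugation.

The surfaces $X_{j-1}$ and $X_j$ are blowups of one surface $Y_j$, at the points $p_j$ and $p'_j$ of $C$ respectively. In both, the exceptional curve has class $e_j$. To see this, choose $a\in W_n$ with $ae_j=E_n$. Multiplying $a$ on the right by an element of $W_J$, arrange that $aJ$ is positive. Then (I2) identifies the two surfaces with $X_{a\xi_{j-1}}$ and $X_{a\xi_{j-1}+q_jE_n}$, which differ only in the last point blown up.

The only case not covered is $n=2$ and $e_j=H-E_1-E_2$. There $J$ is empty, since otherwise all $e_i$ would equal $e_j$. Both surfaces contract to $\mathbb P^1\times\mathbb P^1$, with $C$ embedded by the same two line bundles. So the assertion still holds.

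Let $\beta_j:X_{j-1}\dashrightarrow X_j$ be the resulting birational map. Consider $\beta=\iota\beta_r\cdots\beta_1$, first with $\iota$ holomorphic. It is a local isomorphism at the cusp and at the point $t=0$ of $C$, and it fixes both. At the cusp its eigenvalues are $\delta^2$ and $\delta^3$, so the cusp is a source.

At $t=0$ the eigenvalues are $1/\delta$ and $\nu$. Indeed, pull back $\mathcal O(C)|_C$ to the normalization, and trivialize it over the $t$-line. Each blowdown contributes a simple zero to the action of $\beta$ on this bundle, and each blowup a simple pole. So $\beta$ acts by
$$\kappa\prod_j\frac{t-p_j}{t-p'_j}$$
for a constant $\kappa$. The bundle has degree $9-n$, and the multiplier at the cusp is $\delta^6$. Hence $\kappa=\delta^{n-3}$, and $t=0$ is a sink. Composing with conjugation does not change the moduli of these multipliers.

Let $\Omega$ be the meromorphic 2-form with divisor $-C$ and residue $dt$. For holomorphic $\iota$ we have $\beta^*\Omega=\delta^{-1}\Omega$. In either case $(\beta^2)^*\Omega=\delta^{-2}\Omega$.

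By Lemma 6.1(1), an irreducible curve in $X_j$ disjoint from $C$ has class in $V^\perp\cap K^\perp$. By adjunction it is a smooth rational $(-2)$-curve, and there are finitely many of them. Their union $D^*\supset D_J$ misses the curves contracted by the $\beta_j^{\pm1}$. So all our maps are regular near $D^*$ and preserve it.

### 6.3. Replacing the birational steps by diffeomorphisms

**Lemma 6.2.** *Let $\gamma$ be an embedded arc from $p$ to $p'$ in the smooth locus of a curve $C$ in a complex surface $Y$. Let $O^-\subset\mathrm{Bl}_pY$ and $O^+\subset\mathrm{Bl}_{p'}Y$ be neighbourhoods of the copies of $\gamma$ in the strict transforms of $C$. There are an arbitrarily small neighbourhood $B$ of $\gamma$ and a diffeomorphism $\phi:\mathrm{Bl}_pY\to\mathrm{Bl}_{p'}Y$ such that:*

- *$\phi$ is the identity of $Y$ outside $B$, and sends the exceptional class to minus the exceptional class;*
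- *for every $z$, either $z\in O^-$, or $\phi(z)\in O^+$, or $\phi$ is holomorphic near $z$.*

*Proof.* Take smooth coordinates $(x,y)$ near $\gamma$ that are holomorphic near $p$ and $p'$, with $C=\{y=0\}$. Let $B=\Delta\times\{|y|\le\eta\}$, where $\Delta$ is a thin disc around $\gamma$. In the blowup chart $x=p+sy$, put
$$\mathcal T=\{|s|\le R,\ |y|\le\eta\}.$$
This is a tube around the strict transform of the disc $\ell=\{x=p\}$. Define $\mathcal T'$ and $\ell'$ likewise at $p'$. Choose $\Delta$ thin, $R$ large, and then $\eta$ small. Then
$$\mathrm{Bl}_pB\setminus\mathcal T\subset O^-,\qquad \mathrm{Bl}_{p'}B\setminus\mathcal T'\subset O^+,$$
and the two tubes have disjoint images in $B$.

A finger move of $\ell$ across $\ell'$ gives a diffeomorphism $m$ of $B$, supported in $\operatorname{int}\Delta\times\{|y|<\eta/2\}$. The disc $m(\ell)$ meets $\ell'$ transversely in one positive and one negative point. By composing on both sides with isotopies preserving $\ell$ and $\ell'$, we can move these points and prescribe the germs of $m$ at them, subject only to transversality and the signs. Arrange that $m$ is holomorphic at the positive point. Arrange that the negative point is $m(p)=p'$, with germ $(p+x,y)\mapsto(p'+\bar y,\bar x)$.

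Then $m$ lifts to a diffeomorphism $\phi_0$ of the blowups that reverses the exceptional class. The strict transforms of $m(\ell)$ and $\ell'$ meet only at the positive point.

Let $\sigma$ be a diffeomorphism of $\mathrm{Bl}_pB$, isotopic to the identity relative to a neighbourhood of the boundary, that preserves $y$ and maps $\mathcal T$ into itself. Choose it equal to $(s,y)\mapsto(\epsilon s,y)$ near $\mathcal T\cap\{|y|\le\eta/2\}$. Define $\sigma'$ likewise, and put $\phi=\sigma'^{-1}\phi_0\sigma$.

Suppose $z\in\mathcal T$ and $\phi(z)\in\mathcal T'$. Then $|y(z)|\le\eta/2$, because elsewhere $\phi_0$ is the identity and the tubes are disjoint. So $\sigma(z)$ is $O(\epsilon)$-close to the strict transform of $\ell$, and $\phi_0\sigma(z)$ is $O(\epsilon)$-close to that of $\ell'$. For small $\epsilon$ this happens only near the positive point. All three factors of $\phi$ are then holomorphic at the relevant points. ∎

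The quotient of $C\setminus\{0,\infty\}=\mathbb C^*$ by $\iota$ is a torus or a Klein bottle. By Lemma 6.1(2), the $2r$ points $p_j,p'_j$ with $1\le j\le r$ have distinct images in it. Choose arcs $\gamma_j\subset\mathbb C^*$ from $p_j$ to $p'_j$ whose images are embedded and disjoint. To obtain them, start with short arcs and push their free ends into place by ambient isotopies of the quotient.

Follow the cycle of maps $\beta_1,\dots,\beta_r,\iota$. The forward orbit of $\gamma_j\subset X_j$ stays on $C$ and converges to the sink. On each later visit to $X_{i-1}$ it misses the total preimage of $\gamma_i\subset Y_i$. Hence some neighbourhood $O_j^+$ of it also converges to the sink, while keeping a positive distance from those preimages. Likewise, some neighbourhood $O^-_j$ of $\gamma_j\subset X_{j-1}$ converges backward to the source, while avoiding the total preimages of the $\gamma_i$ in $X_i$.

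Apply Lemma 6.2 with neighbourhoods $B_i$ so small that these orbits and $D^*$ are unaffected. We obtain a diffeomorphism
$$f=\iota\,\phi_r\cdots\phi_1\ \text{ of }X_0,\qquad vf_*=\pm w.$$
Let $\Lambda$ be the complement of the basins of the sink and the source. It is compact and invariant. By Lemma 6.2, $f^2$ is holomorphic near $\Lambda$. Also $\Lambda\cap C=\emptyset$: the forward orbit of a smooth point of $C$ either stays on $C$ and converges to the sink, or enters some $O^-_j$.

### 6.4. The entropy

**Proposition 6.3.** *If $w$ has type (D) with $r\ge2$, then $\pm w$ are good.*

*Proof.* Let $k$ be positive and even. The fixed set of $f^k$ consists of the sink, the source, and a compact analytic subset of $\Lambda$. Isolated fixed points of holomorphic maps have positive index.

A fixed curve is disjoint from $C$, so it is a rational curve in $D^*$. Near it, $f^k$ multiplies $\Omega$ by $\delta^{-k}$. Its normal multiplier is therefore $\delta^{-k}\ne1$. So it is a nondegenerate component of the fixed set, of index $\chi(S^2)=2$. The Lefschetz formula now gives
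$$\#\{\text{hyperbolic fixed points of }f^k\}\le 2+\operatorname{tr}f_*^k.\tag{4}$$

An ergodic measure of positive entropy for $f^2$ is carried by $\Lambda$, where the derivative is complex linear. Its Lyapunov exponents therefore form two equal pairs. Ruelle's inequality for $f^2$ and $f^{-2}$ makes one pair positive and the other negative. So the measure is hyperbolic.

By Katok's theorem [Ka, Theorem 4.3 and its proof], the entropy of a hyperbolic measure is at most the upper exponential growth rate of the number of hyperbolic periodic points. Thus (4) and the variational principle give $h_{\rm top}(f)\le\log\rho(f_*)$.

Finally, $\rho(f_*)=\rho(w)$, since $f_*=\pm w$ on $V$ and $V^\perp$ is definite. Apply Proposition 3.4(b) to $D_J$ and $v$. ∎

## 7. Type (D) with $r=1$

Here $\nu$ does not depend on $q$, and the argument for a sink fails. We use handles instead, as in [WW1].

We need the fitting theorem of Shub and Sullivan [SS, §1] in the following form. Take a Morse–Smale gradient flow on a closed manifold. Let $\phi$ be a diffeomorphism with $\phi(W^u(x))$ transverse to $W^s(y)$ for all critical points $x,y$. Let $A_i$ be the matrix counting, without signs, these intersection points for $x,y$ of index $i$. Then $\phi$ is isotopic to a Smale diffeomorphism of entropy $\log\max_i\rho(A_i)$ that preserves the handle filtration. Composing $\phi$ on both sides with the flow reduces this statement to the one in [SS].

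### 7.1. Fitting relative to an ADE block

**Lemma 7.1.** *Let $U$ be obtained by joining a ball, with one 1-handle each, to collar enlargements of the components $N_i$ of an ADE block $N$. Let the closed manifold $M$ be obtained from $U$ by attaching 2-handles and one 4-handle. Let $\phi$ be a diffeomorphism of $M$ such that:*

- *$\phi(N)=N$, and $\phi(U)$ misses the cocores and the 4-handle;*
- *the images of the cores miss the 4-handle and meet the cocores transversely, with unsigned intersection matrix $A$.*

*Then for each $v\in W(N)$, the isometry $v\phi_*$ is induced by a diffeomorphism with a fixed point and entropy $\log\max(1,\rho(A))$.*

*Proof.* Pushing away from the cocores, we may assume $\phi(U)\subset\operatorname{int}U$. Use Lemma 3.3 to change $\phi$ inside $N$ so that it induces $v\phi_*$ and preserves an admissible function $\mu$. Extend $\mu$ to $M$ with one critical point for each remaining handle. Choose a Morse–Smale gradient adapted to the handles.

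Let $x,y\in N$ be critical points of equal index with $\mu(y)\ge\mu(x)$. Then $\phi(W^u(x))\cap W^s(y)$ is one transverse point if $y=\phi(x)$, and is empty otherwise. This survives a small perturbation, preserving $N$, that achieves transversality everywhere. Also $\phi(W^u(x))$ meets no stable manifold of a critical point outside $N$. So $A_2$ is block triangular, and its diagonal blocks are $A$ and permutation matrices. The part of $A_1$ coming from $N$ is likewise block triangular with permutation blocks.

It remains to control the connecting 1-handles. Let $S$ be the union of the stable manifolds of the critical points of index at least two. Then $M\setminus S$ deformation retracts to the graph $\Gamma$ of unstable manifolds of dimension at most one.

We claim that every loop in $\partial N_i$, based off $S$, is homotopic in $\partial N_i$ to a loop that misses $S$ and is null-homotopic in $N_i\setminus S$. Since $\mu$ is admissible, $N_i$ is a 1-handlebody with 2-handles attached. The flow identifies $\partial N_i\setminus S$ with the complement of the attaching link. So $\pi_1(\partial N_i\setminus S)$ surjects onto both $\pi_1(\partial N_i)$ and $\pi_1(N_i\setminus S)$. The kernel of the first map contains the meridians of the belt circles. Under the second map these become the attaching circles, which normally generate because $N_i$ is simply connected. So that kernel surjects onto $\pi_1(N_i\setminus S)$. This proves the claim.

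Arrange that $\phi$ fixes the central vertex of $\Gamma$. Consider the image of the part of a connecting edge that lies outside $N$. In $U\setminus\operatorname{int}N$, it is homotopic to a sequence of excursions, followed by one connecting edge and a path in $\partial N$. Each excursion runs out to some $\partial N_i$, follows a loop there, and returns. Choose these loops as in the claim.

Homotopies of graphs in a 4-manifold can be realized by isotopies. This one is supported in $\operatorname{int}U\setminus N$, so it preserves the triangular form and the diagonal blocks of $A_2$.

The excursions are now trivial in $M\setminus S$. Remove them by an isotopy supported in $M\setminus S$, which does not change $A_2$. Each connecting edge then crosses exactly one connecting 1-handle, according to the permutation of the $N_i$. Hence $\rho(A_1)\le1$. There are no critical points of index three, and $\rho(A_0)=\rho(A_4)=1$.

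Apply the fitting theorem. The inverse of the resulting map sends the 4-handle into itself, so there is a fixed point. ∎

### 7.2. A normal form

Let $k\ge1$ be least with $e_0\cdot e_k\ne0$. This product is positive, as there is no cancellation. Shifting indices, take $w=us_{e_k}$. Put $m=n-k$.

The orthogonal families $\{e_0,\dots,e_{k-1}\}$ and $\{e_1,\dots,e_k\}$ have isometric complements. This forces $m\ge2$. Indeed, $M_1$ has only one exceptional class, and two intersecting exceptional classes of $M_2$ have complements of different parity. By (F2) we may conjugate so that $e_i=E_{m+1+i}$ for $0\le i<k$.

Put $E=E_{m+1}$. Let $c$ be the cyclic permutation sending $e_i\mapsto e_{i-1}$ for $0<i<k$, and $e_0\mapsto e_{k-1}$. Then $a=c^{-1}u$ fixes $E_{m+2},\dots,E_n$, so by (F2)
$$w=c\,s_E\,a,\qquad a\in W_{m+1},\qquad e:=a^{-1}E\ \text{ satisfies }\ e\cdot E>0 .$$

The next lemma is an instance of partial conjugation in Coxeter groups; compare [He].

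**Lemma 7.2.** *After conjugation by $W_m$, we have $a=va'$ with $v\in W_J$, where $\Phi_J\subset\Phi_m$ is finite, $a'J=J$, and $a'$ sends every positive root of $\Phi_m$ to a positive root.*

*Proof.* A positive root of $\Phi_{m+1}$ pairs nonnegatively with $E$, and pairs to zero exactly when it lies in $\Phi_m$. Attach to $\alpha\in\Phi_m$ the sequence $(a^i\alpha\cdot E)_{i\ge1}$. It vanishes if its first $m+2$ terms do.

Let $R$ be the set of roots with zero sequence. They are orthogonal to $E$, $e$ and $K$, whose span contains a vector of positive square. So $R$ is finite, and it is $a$-invariant.

Order roots lexicographically by their sequences, breaking ties by height. The resulting sign of $\alpha$ is the usual one unless one of $a,\dots,a^{m+2}$ changes the sign of $\alpha$. So the new positive system differs from the usual one by finitely many roots. It is therefore a $W_m$-translate of the usual one: reflecting in a simple root of the wrong sign reduces the discrepancy.

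After conjugating, then, every positive root has lexicographically nonnegative sequence. It follows that $R=\Phi_J$ for some $J$, and that $a$ sends $\Phi_m^+\setminus\Phi_J$ to positive roots outside $\Phi_J$. Write $a=va'$ as in (F3). Since $W_J$ permutes the positive roots outside $\Phi_J$, the lemma follows. ∎

Thus $w=vw'$ with $w'=cs_Ea'$, and $a'^{-1}E=e$.

### 7.3. Positivity

**Proposition 7.3.** *If $w$ has type (D) with $r=1$, then $\pm w$ are good.*

*Proof.* Let $Y$ be the surface of §5 with $m$ blowups and $\xi=0$. Let $T\subset Y$ be the total transform of the flex tangent $y=0$. It is a tree of $m+1$ smooth rational curves whose classes form a basis of $H_2(Y)$, and it contains $D_J$. The complement of a plumbing neighbourhood $P$ of $T$ is a ball.

Let $\zeta$ be the projection of $a'E$ to $H_2(Y)$. It is orthogonal to $J$. The surfaces $X_{\epsilon\zeta}$ form a smooth holomorphic family with central fibre $Y$, and all contain $D_J$. Pick a general point on each component of $T$ outside $D_J$. Choose a smooth trivialization $\Theta_\epsilon:X_{\epsilon\zeta}\to Y$ that preserves $D_J$ and is holomorphic over fixed neighbourhoods of these points. Take $P$ so thin that its fibres $\Delta_i$ over these points are holomorphic discs in those neighbourhoods.

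*The manifold.* For small real $\tau\neq0$, the surface $X_{\tau E}$ is the blowup of $Y$ at a point of $\operatorname{int}P\setminus T$. Blow up $k-1$ further general real points of $\operatorname{int}P$ to obtain $M\cong M_n$. Let $S_l$ be the exceptional curve of class $e_l$, for $0\le l<k$. Put $T^+=T\cup\bigcup S_l$.

In each sphere of $T^+$ outside $D_J$, join a vertex by arcs to the points where that sphere meets the others. Add $k$ arcs over $P$ connecting the components of $T^+$. Call the resulting graph $\mathfrak t$. Since $T$ is a tree, a thin regular neighbourhood $U$ of $D_J\cup\mathfrak t$ has the form required in Lemma 7.1.

The standard handle decomposition of $P\#k\overline{\mathbb{CP}}{}^2$ builds $M$ from $U$ with 2-handles and the 4-handle $Y\setminus \operatorname{int}P$. The cores are the discs of $T^+\setminus \operatorname{int}U$. The cocores are the $\Delta_i$ and, for each $l$, a close push-off of $S_l$ tubed along an arc to the 4-handle. Here we use that the core and cocore in $\overline{\mathbb{CP}}{}^2$ close up to two lines.

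*The map.* By Lemma 7.2, (I2) and (I1), there are isomorphisms
$$X_{\tau E}\cong X_{\tau a'E}\cong X_{\epsilon a'E}$$
whose composite induces $a'$. The last surface is a one-point blowup of $X_{\epsilon\zeta}$. As $\epsilon\to0$, the scaling in (I1) pushes every compact subset of the plane that misses the cusp toward the line $y=0$. So for small $\epsilon$, the composite
$$M\to X_{\epsilon\zeta}\xrightarrow{\Theta_\epsilon}Y$$
sends $T^+\cup\mathfrak t$ into $\operatorname{int}P$.

After a local adjustment of $\Theta_\epsilon$, this composite presents $M$ as a blowup of $Y$ at $k$ points of $\operatorname{int}P$ off $D_J$ and the $\Delta_i$. Its exceptional curves are the curve of class $e$ and $S_1,\dots,S_{k-1}$. Move these $k$ points to the original centres of $S_{k-1},S_0,\dots,S_{k-2}$ respectively, along arcs in $\operatorname{int}P$ that miss $D_J$ and the $\Delta_i$. End with an antiholomorphic germ at the first point and holomorphic germs at the others. This yields a diffeomorphism $\phi$ of $M$ that induces $w'$ and preserves $D_J$.

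*The intersections.* Let $Z$ be a component of $T^+$, and expand $w'[Z]$ in the basis given by the components of $T^+$.

- The disc $\phi^{-1}(\Delta_i)$ is holomorphic, with boundary off $Z$. So it meets $Z$ positively. The intersection number is the coefficient in $w'[Z]$ of the component dual to $\Delta_i$.
- The sphere $\phi^{-1}(S_{k-1})$ is the holomorphic curve of class $e$. It is not a component of $T^+$, because $e\cdot E>0$. So it meets $Z$ positively. Because of the factor $s_E$, the number $Z\cdot e$ is the coefficient of $[S_{k-1}]$ in $w'[Z]$.
- For $l\ge1$ we have $\phi(S_l)=S_{l-1}$. So the push-off of $S_{l-1}$ meets $\phi(Z)$ once if $Z=S_l$, and not at all otherwise. This is again the corresponding coefficient.

Perturb $\phi$ by small holomorphic translations near the intersection points, so that they become transverse and lie off $\mathfrak t$. Choose the tubes in general position, and take $U$ thin. Isotope $\phi$ near $D_J$ so that it preserves a block $N$ around $D_J$.

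The hypotheses of Lemma 7.1 now hold. The unsigned matrix $A$ is exactly the matrix of $w'$ on $L/\mathbb ZJ$. Since $w=w'$ on this quotient, $\rho(A)\le\rho(w)$. Hence $w=vw'$ is good.

For $-w$, precompose $\phi$ with the complex conjugation of $M$ before perturbing. Conjugation preserves each component of $T^+$, so $A$ is unchanged. ∎

## 8. Proof of the theorem

We induct on $b_2(M)$. On $\mathbb{CP}^2$ and $S^2\times S^2$, every isometry is induced by the identity, complex conjugation, the exchange of factors, or the product of the last two. Each of these has finite order and a fixed point. Proposition 3.4(a) then handles $M_1$.

For $n\ge2$, by (F1) we must show that $\pm w$ are good for every $w\in G_n$. Apply Proposition 2.1.

- Type (A) follows from the induction hypothesis and Proposition 3.4(a).
- Type (B) is Proposition 4.1.
- Type (C) is Proposition 5.1.
- Type (D) is Propositions 6.3 and 7.3.

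So every isometry induced by a diffeomorphism is good. As explained in §1, the theorem follows. ∎

## References

[Bo] N. Bourbaki, *Groupes et algèbres de Lie*, Chapters IV–VI, Hermann, 1968.

[Br] E. Brieskorn, Singular elements of semi-simple algebraic groups, *Actes du Congrès International des Mathématiciens* (Nice, 1970).

[DO] I. Dolgachev and D. Ortland, *Point sets in projective spaces and theta functions*, Astérisque 165 (1988).

[FL] B. Farb and E. Looijenga, Entropy-minimizing diffeomorphisms of pseudo-Anosov type on K3 surfaces, arXiv:2507.13139.

[Gr] M. Gromov, On the entropy of holomorphic maps, *Enseign. Math.* 49 (2003).

[Ha] B. Harbourne, Blowings-up of $\mathbb P^2$ and their blowings-down, *Duke Math. J.* 52 (1985).

[He] X. He, Minimal length elements in some double cosets of Coxeter groups, *Adv. Math.* 215 (2007).

[Ka] A. Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms, *Publ. Math. IHÉS* 51 (1980).

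[Le] S. E. B. Lee, Isotopy classes of involutions of del Pezzo surfaces, arXiv:2202.10616.

[LL] B.-H. Li and T.-J. Li, On the diffeomorphism groups of rational and ruled 4-manifolds, *J. Math. Kyoto Univ.* 46 (2006).

[LLR] S. E. B. Lee, T. Lewis and S. Raman, Cyclic Nielsen realization for del Pezzo surfaces, arXiv:2504.17235.

[Lo] E. Looijenga, A period mapping for certain semi-universal deformations, *Compositio Math.* 30 (1975).

[McC] D. McCullough, Isometries of elliptic 3-manifolds, *J. London Math. Soc.* 65 (2002).

[McM] C. McMullen, Dynamics on blowups of the projective plane, *Publ. Math. IHÉS* 105 (2007).

[Pa] K. Parkhe, Smooth gluing of group actions and applications, *Proc. Amer. Math. Soc.* 143 (2015).

[Qu] F. Quinn, Isotopy of 4-manifolds, *J. Differential Geom.* 24 (1986); with the correction by D. Gabai, D. Gay, D. Hartman, V. Krushkal and M. Powell, *Pseudo-isotopies of simply connected 4-manifolds*.

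[Sl] P. Slodowy, *Simple singularities and simple algebraic groups*, Lecture Notes in Math. 815, Springer, 1980.

[SS] M. Shub and D. Sullivan, Homology theory and dynamical systems, *Topology* 14 (1975).

[Ue] T. Uehara, Rational surface automorphisms with positive entropy, arXiv:1009.2143.

[Wa] C. T. C. Wall, Diffeomorphisms of 4-manifolds, *J. London Math. Soc.* 39 (1964).

[WW1] Z. W. Wang and A. Wilkinson, Entropy-minimizing Smale diffeomorphisms on rational surfaces, arXiv:2612.00771.

[WW2] Z. W. Wang and A. Wilkinson, Smale fittings of minimal entropy in dimension at least six, arXiv:2612.00799.

[Yo] Y. Yomdin, Volume growth and entropy, *Israel J. Math.* 57 (1987).
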